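\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bc}{\mathbf c}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bu}{\mathbf u}

\title[Galois orbits of postcritically finite polynomials]{On Galois orbits of postcritically finite polynomials of prime degree with several critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The portrait of a postcritically finite polynomial is the finite dynamical system formed by its critical orbits. It is invariant under the absolute Galois group of $\Q$. We show that for cubic polynomials it is almost always the only invariant: for a proportion $1-O(m^{-1+\varepsilon})$ of the portraits with $m$ points, the cubic polynomials with that portrait form one Galois orbit.

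For any odd prime degree $p$ and any number $s\geq2$ of distinct critical points, we show that the same proportion of portraits carry at most $(p-1)^{s-1}$ Galois orbits, each of size comparable to $p^m$. The proofs use an Eisenstein criterion for systems of equations and an induction in which critical points are merged one at a time.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial is \emph{postcritically finite} if all its critical points have finite orbits. By Thurston's rigidity theorem, prescribing the combinatorics of these orbits leaves finitely many monic centered polynomials of a given degree. Their coefficients are algebraic, so the absolute Galois group $G_\Q$ permutes them.

To be precise, fix the degree and the multiplicities $\nu_1,\dots,\nu_s$ of the distinct critical points. A \emph{portrait} is a finite set $P$ with a map $\phi:P\to P$ and distinct elements $\bc_1,\dots,\bc_s$ whose forward orbits cover $P$. Its \emph{size} is $m=|P|$. Let $\Sigma(P)$ be the set of monic centered polynomials $f$, with marked critical points $c_i$ of multiplicities $\nu_i$, for which $\bc_i\mapsto c_i$ extends to an injection $P\to\C$ carrying $\phi$ to $f$.

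\begin{question}\label{question}
Is $\Sigma(P)$ a single orbit of $G_\Q$?
\end{question}

For one critical point, this question goes back to Milnor (\cite[Remark 3.5]{Mi}). Goksel (\cite{G1}, \cite{G2}), Buff, Epstein and Koch (\cite{BEK}), and Benedetto and Goksel (\cite{BG}) answered versions of it for families of period at most $3$. They work in degree $p$ or $p^e$, and use total ramification at the prime $p$.

With several critical points, attention has gone to the geometric form of the question, in which one critical orbit is prescribed and the others are free. Arfeux and Kiwi (\cite{AK}) proved that the periodic curves of cubic polynomials are irreducible, and \cite{BEK} does the same for the prefixed curves. Patra (\cite{Pa}) extended the latter result to all odd prime degrees, and to the \emph{mixed critical} loci where some critical points coincide. When all the critical orbits are prescribed, much less is known. Ingram (\cite{I}) proved that postcritically finite polynomials of a given degree have bounded height, so their Galois orbits grow with $m$. The cubic ones defined over $\Q$ are listed in \cite{AMT}. We know of no earlier result that bounds the number of Galois orbits for a typical portrait.

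Here we answer Question \ref{question} for almost all portraits of cubic polynomials. Portraits are counted up to isomorphisms respecting the labels. A property holds for \emph{almost every portrait} if, for each $\varepsilon>0$, it fails for a proportion $O(m^{-1+\varepsilon})$ of the portraits of size $m$.

\begin{theorem}\label{theorem1}
Consider cubic polynomials with two distinct critical points. For almost every portrait $P$, the set $\Sigma(P)$ is exactly one $G_\Q$-orbit. The same is true in every odd prime degree, for two critical points of coprime multiplicities.
\end{theorem}

The portraits in question are described explicitly in Theorem \ref{bicritical}. For example, let the critical points of a cubic have preperiods $k_1\neq k_2$ and land on different cycles, of periods $n_1,n_2$. Let $e_i$ be the distance from $k_i-1$ to the nearest multiple of $n_i$. Then there is one Galois orbit as soon as
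\[
k_i\geq\log_3(Cm)\quad\text{and}\quad 0<e_i\leq \frac{n_i}{2}-\log_3(Cm)\qquad(i=1,2),
\]
where $m=k_1+n_1+k_2+n_2$ and $C$ is an absolute constant.

\subsection{Any number of critical points}
In general we answer Question \ref{question} up to a factor that does not depend on the portrait.

\begin{theorem}\label{theorem2}
Fix an odd prime degree $p$ and any multiplicities $\nu_1,\dots,\nu_s$, with $s\geq2$. For almost every portrait $P$, the set $\Sigma(P)$ is non-empty and consists of at most $(p-1)^{s-1}$ orbits of $G_\Q$. Each orbit has at least $C^{-1}p^m$ elements, where $C$ depends only on $p$.
\end{theorem}

By B\'ezout's theorem $|\Sigma(P)|\leq p^m$ for every portrait, so the lower bound has the best possible order. We may also count polynomials instead of portraits.

\begin{corollary}\label{coro}
In the setting of Theorem \ref{theorem2}, consider all postcritically finite polynomials whose portrait has size $m$. Apart from a proportion $O(m^{-1+\varepsilon})$ of them, each has at least $C^{-1}p^m$ Galois conjugates and, when $p=3$, is Galois conjugate to every other polynomial with its portrait.
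\end{corollary}

\subsection{Sketch of proof}
\subsubsection{Inertia orbits} Modulo $p$, our polynomials are conjugate to the Frobenius map. So the cycles of $P$ reduce to Frobenius orbits in $\overline\F_p$, and this divides $\Sigma(P)$ into residue classes. On each class, $\Sigma(P)$ is cut out by $s$ equations of Eisenstein shape. Several such equations need not define a field. We give a criterion under which their wild parts do (Theorem \ref{eisenstein}), and verify it with a Cauchy determinant. It follows that each class consists of $(p-1)^{s-1}$ inertia orbits.

\subsubsection{Proof of Theorem \ref{theorem2}} The number of classes grows exponentially with the periods, so a global argument is needed to join them. Omitting the last equation $h=0$ leaves a curve. Its classes remain separated over a $p$-adic disc in the $h$-line whose radius is doubly exponential in the length of the omitted branch. A determinant estimate then shows that a Galois orbit meets almost every class met by its component of the curve. That component contains polynomials with one critical point fewer, so by induction it meets almost all classes.

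\subsubsection{Proof of Theorem \ref{theorem1}} For $s=2$, Weil's bound shows that in a positive proportion of the classes a Frobenius element permutes the $p-1$ inertia orbits transitively. Any two Galois orbits meet a common class of this kind.

\subsubsection{Sources of the method} The use of reduction modulo $p$ for integrality and transversality follows Epstein (\cite{E}). The one variable Eisenstein structure is that of \cite{G1}, \cite{G2} and \cite{BEK}. Specializing to the unicritical family is an idea of \cite{BEK}, and the chain of mixed critical loci comes from \cite{Pa}. Our determinant is an interpolation determinant in the sense of Laurent (\cite{La}). The inequality it yields is a relative of Bost's slope inequalities (\cite{Bos}) and of the holonomy bounds of \cite{CDT}.

\subsection{Outline of the paper}
Sections \ref{prelim} and \ref{notations} set up the equations and the notation. Section \ref{tools} contains the tools, including the Eisenstein criterion. Inertia orbits are determined in Section \ref{local}, and Galois orbits are studied in Section \ref{global}. Section \ref{bi} treats two critical points. In Section \ref{count} we count portraits and deduce the results above. Section \ref{remaining} describes what is left open.

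\section{Preliminaries}\label{prelim}

\subsection{Normal form}
Let $p$ be an odd prime, let $s\geq1$, and let $\nu_1,\dots,\nu_s$ be positive integers with sum $p-1$. The monic centered polynomials with these critical multiplicities are
\begin{equation}\label{normal}
f(z)=b+p\int_0^z\prod_{i=1}^s(w-c_i)^{\nu_i}\,dw,\qquad \sum_{i=1}^s\nu_ic_i=0 .
\end{equation}
We allow the $c_i$ to coincide. The parameters $(c,b)$ form an affine space of dimension $s$ over $\Z_{(p)}$, with coordinates $c_1,\dots,c_{s-1},b$. The difference $f(z)-z^p-b$ is $p$ times a form of degree $p$ in $(z,c)$ with coefficients in $\Z_{(p)}$.

\subsection{Extended portraits}
The induction requires marked cycles that attract no critical point. An \emph{extended portrait} is defined like a portrait, except that the orbits of the $\bc_i$ need only cover the non-periodic elements, and there are at most $p-1$ cycles. Then $\Sigma(P)$ is the set of polynomials \eqref{normal} together with an equivariant injection $P\to\C$ sending $\bc_i$ to $c_i$. Every portrait is an extended portrait, with the same set $\Sigma(P)$.

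\subsection{Branches and shadows}
Number the $\bc_i$ so that their preperiods satisfy $k_1\geq\dots\geq k_s$. Let $P_0$ be the set of periodic elements, and let $P_r$ be the union of $P_0$ and the orbits of $\bc_1,\dots,\bc_r$. The $r$-th \emph{branch} is
\[
P_r\setminus P_{r-1}=\{\bc_r,\phi(\bc_r),\dots,\phi^{\ell_r}(\bc_r)\},
\]
where $\ell_r=-1$ if it is empty. Otherwise its last element is $\bx_r=\phi^{\ell_r}(\bc_r)$.

The \emph{shadow} of $\bu\in P$ is the unique $\hat\bu\in P_0$ with $\phi^j(\hat\bu)=\phi^j(\bu)$ for all large $j$. We call $P$ \emph{admissible} if
\begin{itemize}
\item[(A1)] the integers $\ell_1,\dots,\ell_s$ are positive and pairwise distinct;
\item[(A2)] the $2s$ shadows $\hat\bc_1,\dots,\hat\bc_s,\hat\bx_1,\dots,\hat\bx_s$ are pairwise distinct.
\end{itemize}
Until the end of Section \ref{bi}, $P$ is an admissible extended portrait.

For each $r$, fix $\by_r\in P_{r-1}$ with $\phi^{\ell_r+1}(\by_r)=\phi(\bx_r)$. If $\phi(\bx_r)$ is periodic, take $\by_r=\hat\bc_r$. Otherwise $\phi(\bx_r)$ lies on the orbit of some $\bc_i$ with $i<r$, and we take $\by_r=\phi^{k_i-k_r}(\bc_i)$. Since $\by_r\ne\bc_r$ and $\hat\by_r=\hat\bc_r$, condition (A2) shows that $\by_r$ is none of the $\bc_i$.

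The map $\phi$ is injective on $P\setminus\{\bx_1,\dots,\bx_s\}$, and the $\phi(\bx_r)$ are distinct by (A2). So the only pairs of distinct elements with the same image are
\begin{equation}\label{pairs}
\{\bx_r,\ \phi^{\ell_r}(\by_r)\},\qquad 1\leq r\leq s .
\end{equation}

\subsection{The equations $F_r$}
Let $n_1,\dots,n_q$ be the lengths of the cycles of $P$. Choose a base element on each cycle and attach to it a variable $z_j$. Let $X\subset\mathbb A^{s+q}$ be the $\Z_{(p)}$-scheme defined by
\begin{equation}\label{cycles}
f^{n_j}(z_j)-z_j=0,\qquad 1\leq j\leq q .
\end{equation}
To each $\bu\in P$ corresponds a polynomial function $u$. It is the appropriate iterate of $z_j$ if $\bu$ is on the $j$-th cycle, and the appropriate iterate of $c_r$ if $\bu$ is on the $r$-th branch. In particular we have functions $x_r=f^{\ell_r}(c_r)$ and $y_r$. Put
\[
x'_r=f^{\ell_r}(y_r),\qquad F_r=\frac{f(x_r)-f(x'_r)}{x_r-x'_r}.
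\]
Then $F_r$ is a polynomial over $\Z_{(p)}$. By induction on $r$, at any point of $X$ with $F_1=\dots=F_r=0$, the map $\bu\mapsto u$ is equivariant on $P_r$. Thus $\Sigma(P)$ is the set of points of $X$ at which all the $F_r$ vanish and $\bu\mapsto u$ is injective. We call a point of $X$ \emph{faithful} if this map is injective on $P_0$.

\section{Notations}\label{notations}
\begin{itemize}
\item $m=|P|$, $N_i=p^{\ell_i}$, $g=(p-1)^{s-1}$ and $D=(p-1)^sN_1\cdots N_s$.
\item For each place $v$ of $\Q$ we fix an embedding $\overline\Q\to\C_v$. We write $|\cdot|$ for the absolute value on $\C_p$, with $|p|=1/p$. A bar denotes reduction to $\F=\overline\F_p$.
\item $W\subset\C_p$ is the ring of Witt vectors of $\F$, $K=W[1/p]$, and $\pi^{p-1}=-p$. An \emph{inertia orbit} is an orbit of $\mathrm{Gal}(\overline K/K)$. An inertia orbit of algebraic points lies in one $G_\Q$-orbit.
\item $H=\max(1,|c_1|,\dots,|c_s|,|b|^{1/p})$, a function on $X(\C_p)$.
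\item $\Gamma$ is the set of injections $\gamma:P_0\to\F$ with $\gamma(\phi(\bu))=\gamma(\bu)^p$, modulo translation by $\F_p$. Its elements are called \emph{classes}. Frobenius has at least $\max(p,p^n/2n)$ orbits of each length $n$ on $\F$. Hence $|\Gamma|$ is comparable to $p^{|P_0|}$, with constants depending only on $p$.
\item $C,C_1,C_2$ are positive constants depending only on $p$. The value of $C$ may change between occurrences.
\item $B_v\geq1$ denotes constants depending only on $p$ and $v$, equal to $1$ for all but finitely many $v$. We enlarge them finitely many times.
\end{itemize}

\section{Basic lemmas and tools}\label{tools}

\subsection{Size of the parameters}

\begin{lemma}\label{size}
Consider a point of $X(\C_p)$ with $F_1=\dots=F_{s-1}=0$. Then $|z_j|\leq H$ for all $j$. If $H>1$, then $|F_s|=H^{(p-1)N_s}$ and, when $s\geq2$, $|c_s-c_1|=H$.
\end{lemma}

\begin{proof}
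If $|w|>H$ then $|f(w)|=|w|^p$. So preperiodic points have absolute value at most $H$. This applies to $z_j$, to $x_s'$, and to $f(c_i)$ for $i<s$.

Let $H>1$. For $|w|\leq H$ we have $|f(w)-w^p-b|<H^p$, so $|c_i^p+b|<H^p$ for $i<s$. Suppose the same held for $i=s$. Since $\sum\nu_ic_i^p\equiv(\sum\nu_ic_i)^p$ modulo $p$ as forms, we have $|\sum\nu_ic_i^p|<H^p$. It would follow that $|(p-1)b|<H^p$, and then that $|c_i|<H$ for all $i$. This contradicts the definition of $H$.

Hence $|f(c_s)|=|c_s^p+b|=H^p$. If $s\geq2$, this gives $|c_s^p-c_1^p|=H^p$, so $|c_s-c_1|=H$. It also gives $|x_s|=H^{N_s}>H$, so $|F_s|=|x_s|^{p-1}$.
\end{proof}

The next lemma is due to Ingram (\cite{I}). We recall the argument.

\begin{lemma}\label{bounded}
If \eqref{normal} is postcritically finite, then $b$ and all its preperiodic points have $v$-adic absolute value at most $B_v$.
\end{lemma}

\begin{proof}
Write $b=\beta^p$ and $H_v=\max(|c_i|_v,|\beta|_v)$. The $f(c_i)$ are forms of degree $p$ in $(c,\beta)$. They have no non-trivial common zero, because a monic centered polynomial whose only critical value is $0$ equals $z^p$. By the Nullstellensatz, $\max_i|f(c_i)|_v\geq B_v^{-1}H_v^p$. On the other hand, points with $|w|_v>B_v\max(1,H_v)$ escape to infinity. These two facts bound $H_v$, and then the preperiodic points.
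\end{proof}

\subsection{The class of a point}

\begin{lemma}\label{class}
Consider a point of $X(\C_p)$ with $H^{p-1}<p$, and let $\alpha$ be a fixed point of $f$. Then $f^n(z)-z$ has simple roots for all $n\ge1$. If the point is faithful, then $\bu\mapsto\overline{u-\alpha}$, for $\bu\in P_0$, defines a class. This class is determined by the reductions of the differences $u-u'$, for $\bu,\bu'\in P_0$.
\end{lemma}

\begin{proof}
We have $|\alpha|\leq H$. By \eqref{normal}, for $0<j<p$ the coefficient of $w^j$ in $f(\alpha+w)-\alpha$ has absolute value at most $H^{p-j}/p<1$. So this polynomial reduces to $w^p$, and $f^n(\alpha+w)-\alpha-w$ reduces to the separable polynomial $w^{p^n}-w$. This proves the first two claims. Two equivariant injections with the same differences differ by a constant fixed by Frobenius, which proves the last one.
\end{proof}

\subsection{An Eisenstein criterion for systems of equations}

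\begin{theorem}\label{eisenstein}
Let $N_1,\dots,N_s>1$ be pairwise distinct powers of $p$, and let $V_1,\dots,V_s$ be units of $W[[t_1,\dots,t_s]]$. Put
\[
\lambda_{ij}=\frac{1}{\overline V_i(0)}\,\frac{\partial\overline V_i}{\partial t_j}(0)\in\F .
\]
Assume that whenever $I,J\subset\{1,\dots,s\}$ and $|I|=|J|+1$, the matrix $(\lambda_{ij})_{i\in I,j\in J}$ becomes invertible on adding a column of ones. Then the system
\[
t_i^{N_i}=\pi V_i(t),\qquad 1\leq i\leq s,
\]
has exactly $N_1\cdots N_s$ solutions with all $|t_i|<1$. They are simple, and they are conjugate over $K(\pi)$.
\end{theorem}

\begin{proof}
The $s$ equations and $\pi$ form a system of parameters of the regular local ring $W[\pi][[t]]$. So the quotient by the equations is free over $W[\pi]$, of rank $N_1\cdots N_s$. It suffices to show that any solution generates a field $E$ of degree $e\geq N_1\cdots N_s$ over $K(\pi)$.

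In this proof, number the variables so that $N_1<\dots<N_s$. The extension is totally ramified. If $\varpi$ is a uniformizer of $E$, then
\[
\mathcal O_E/\pi=\F[\varpi]/(\varpi^e).
\]
At the solution we have $t_i=\varpi^{d_i}u_i$, where $d_i=e/N_i$ and $u_i$ is a unit. Note that $2d_i<e$. Expand $t_i$ in $\F[\varpi]/(\varpi^{2d_i})$, and let $Q_i$ be the largest power of $p$ dividing all the exponents that occur. Then $Q_i$ divides $d_i$, and $u_i$ is a polynomial in $\varpi^{Q_i}$ modulo $\varpi^{d_i}$. Raising to the power $N_i$ in characteristic $p$, we find that $u_i^{N_i}$ is a polynomial in $\varpi^{Q_iN_i}$ modulo $\pi$. Moreover,
\begin{equation}\label{ratio}
V_i(t)/V_s(t)=u_i^{N_i}/u_s^{N_s}.
\end{equation}

Fix $2\leq r\leq s$, and apply the hypothesis with $I=\{r-1,\dots,s\}$ and $J=\{r,\dots,s\}$. It says that $t_1,\dots,t_{r-1}$, together with the series
\[
\overline V_i/\overline V_s-(\overline V_i/\overline V_s)(0),\qquad r-1\leq i<s,
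\]
form a system of coordinates of $\F[[t]]$. Write $t_r$ as a power series in these coordinates, and evaluate at the solution modulo $\varpi^{2d_r}$. The terms involving $t_1,\dots,t_{r-1}$ vanish, because $d_j\geq pd_r$ for $j<r$. By \eqref{ratio}, the remaining terms are polynomials in $\varpi^Q$, where $Q=\min_{i\geq r-1}Q_iN_i$. Therefore
\begin{equation}\label{Qineq}
Q_r\geq\min_{i\geq r-1}Q_iN_i .
\end{equation}

Suppose we know that $Q_r\leq Q_i$ for all $i\geq r$, which is trivial for $r=s$. Then the terms with $i\geq r$ in \eqref{Qineq} exceed $Q_r$, so $Q_r\geq Q_{r-1}N_{r-1}$. By descending induction this holds for all $r\geq2$. Hence
\[
e=N_sd_s\geq N_sQ_s\geq N_sN_{s-1}\cdots N_1. \qedhere
\]
\end{proof}

\subsection{Two known theorems}

\begin{theorem}[Bousch \cite{Bou}, Lau and Schleicher \cite{LS}, Morton \cite{Mo}]\label{bousch}
Let $f(z)=z^d+b$ with $d\geq2$, and let $L\geq1$. The Galois group of $f^L(z)-z$ over $\C(b)$ consists of all permutations of the roots that commute with $f$.
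\end{theorem}

\begin{theorem}[Weil, see {\cite[Theorem 5.41]{LN}}]\label{weil}
Let $\psi$ be a multiplicative character of $\F_{p^n}$. Let $G\in\F_{p^n}(w)$ have $r$ distinct zeros and poles in $\F$, one of which has order not divisible by the order of $\psi$. Then the sum of $\psi(G(w))$, over the $w\in\F_{p^n}$ that are neither zeros nor poles, has modulus at most $rp^{n/2}$.
\end{theorem}

\section{Inertia orbits in $\Sigma(P)$}\label{local}

By Lemma \ref{size}, every point of $X(\C_p)$ at which all the $F_r$ vanish has $H=1$, and hence has integral coordinates. Let $\Sigma_\gamma$ be the set of faithful such points of class $\gamma$. Let $\mathcal J$ be the Jacobian determinant of the square system formed by \eqref{cycles} and $F_1,\dots,F_s$.

\begin{proposition}\label{inertia}
The set $\Sigma(P)$ is the disjoint union of the $\Sigma_\gamma$, $\gamma\in\Gamma$, and $\mathcal J$ does not vanish on it. Each $\Sigma_\gamma$ has $D$ elements and consists of $g$ inertia orbits of size $D/g$. These orbits correspond bijectively to the solutions $(\xi_2,\dots,\xi_s)$ in $\F$ of
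\begin{equation}\label{kappa}
\xi_i^{p-1}=\kappa_i(\gamma):=\prod_{j=1}^s\left(\frac{\gamma(\hat\bx_i)-\gamma(\hat\bc_j)}{\gamma(\hat\bx_1)-\gamma(\hat\bc_j)}\right)^{\nu_j},
\end{equation}
where $\xi_i$ is the reduction of $(x_i-x_i')/(x_1-x_1')$.
\end{proposition}

\begin{proof}
\emph{Reduction.} At a point of $\Sigma_\gamma$ the map $\bar f=z^p+\bar b$ is injective on $\F$. So each element of $P$ has the same reduction as its shadow. Using $\sum\nu_ic_i=0$ and $\sum\nu_i\equiv-1$, we get
\begin{equation}\label{residue}
\bar u=\bar\alpha+\gamma(\hat\bu)\quad(\bu\in P),\qquad \bar b=\bar\alpha-\bar\alpha^p,\qquad \bar\alpha=\sum_i\nu_i\gamma(\hat\bc_i).
\end{equation}
Conversely, for every class $\gamma$ these formulas define a point $a_\gamma\in X(\F)$. Then $\Sigma_\gamma$ is the set of common zeros of the $F_r$ on $X$ that reduce to $a_\gamma$.

By (A2), the elements $\bar c_1,\dots,\bar c_s,\bar x_1,\dots,\bar x_s$ are distinct at $a_\gamma$. In particular $f'(x_r)\neq0$ on $\Sigma_\gamma$, so $F_r=0$ forces $x_r\neq x_r'$. Suppose two distinct elements of $P$ had the same value at a point of $\Sigma_\gamma$. As the point is faithful, their orbits would merge, and one of the pairs \eqref{pairs} would have equal values. This is impossible, so $\Sigma_\gamma\subset\Sigma(P)$.

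\emph{Coordinates.} Modulo $p$ we have $d(f(w))=db$ for any polynomial function $w$. Thus $X$ is \'etale over the parameter space at $a_\gamma$. Also $du=db$ on $X$ modulo $p$, for every $\bu\in P$ other than the $\bc_i$. Put $t_i=c_i-y_i$. These functions vanish at $a_\gamma$, and
\[
dt_i=dc_i-db,\qquad \sum_i\nu_i\,dt_i=db\pmod p.
\]
So the completed local ring of $X_W$ at $a_\gamma$ is $W[[t_1,\dots,t_s]]$.

\emph{Equations.} We can write
\[
\frac{f(x)-f(x')}{x-x'}=(x-x')^{p-1}+pG(x,x'),
\]
where $G$ has coefficients in $\Z_{(p)}[c]$ and $G(x,x)=\prod_j(x-c_j)^{\nu_j}$. Also $x_i-x_i'\equiv t_i^{N_i}$ modulo $p$. Since $p\geq3$, it follows that
\[
F_i=t_i^{(p-1)N_i}+pU_i,\qquad U_i\equiv\prod_j(x_i-c_j)^{\nu_j}\pmod{(p,\,t_i^{N_i})}.
\]
The series $U_i$ is a unit, so $U_i=V_i^{p-1}$ with $V_i\in W[[t]]$. Therefore $\Sigma_\gamma$ is the disjoint union, over all $s$-tuples $(\omega_i)$ of $(p-1)$-th roots of unity, of the solution sets of
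\begin{equation}\label{system}
t_i^{N_i}=\pi\,\omega_iV_i(t),\qquad 1\leq i\leq s .
\end{equation}

As $d(x_i-c_j)=-dt_j$ modulo $p$, the matrix in Theorem \ref{eisenstein} is
\[
\lambda_{ij}=\frac{\nu_j}{\bar x_i-\bar c_j},
\]
and $\nu_j\neq0$ in $\F$. Suppose the hypothesis of that theorem failed for some $I,J$. We would get a non-zero rational function $\mu+\sum_{j\in J}\mu_j/(w-\bar c_j)$ vanishing at the $|J|+1$ points $\bar x_i$, $i\in I$. Its numerator has degree at most $|J|$, so this cannot happen.

Hence each system \eqref{system} has $N_1\cdots N_s$ simple solutions, conjugate over $K(\pi)$. In particular $\mathcal J\neq0$ at these points, and they are algebraic. The group $\mathrm{Gal}(K(\pi)/K)$ multiplies all the $\omega_i$ by a common, arbitrary $(p-1)$-th root of unity. So the inertia orbits correspond to the ratios $\omega_i/\omega_1$. Finally $|p|<|\pi|$, so $(x_i-x_i')/(x_1-x_1')$ has the same reduction as $\omega_iV_i(0)/(\omega_1V_1(0))$. This gives \eqref{kappa}.
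\end{proof}

\section{Galois orbits in $\Sigma(P)$: induction through the mixed critical cases}\label{global}

Fix a $G_\Q$-orbit $A\subset\Sigma(P)$, and put
\[
h=F_s,\qquad R=p^{N_s/2}.
\]
Since $\mathcal J\neq0$ on $A$, the subscheme $F_1=\dots=F_{s-1}=0$ of $X_\Q$ is a smooth curve near $A$, with $h$ as a local parameter at each point of $A$. Let $Y$ be its $\Q$-irreducible component through $A$.

By Lemma \ref{size}, a subset of $Y(\C_p)$ on which $h$ is bounded is itself bounded. So $h$ has a pole at every place at infinity of $Y$, and $\Q[Y]$ is a free $\Q[h]$-module of finite rank $\delta$. When $s\geq2$, the same argument shows that $c_s-c_1:Y\to\mathbb A^1$ is finite, hence surjective.

\subsection{Splitting of the curve over a large disc}
Let $\mathcal T$ be the ring of power series in $h$ over $\C_p$ that converge on $|h|\leq R$. It is a principal ideal domain. Put
\[
\mathcal B=\Q[Y]\otimes_{\Q[h]}\mathcal T .
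\]
This is the affinoid algebra of the set $Y_R$ of points of $Y(\C_p)$ with $|h|\leq R$.

\begin{lemma}\label{split}
Every point of $Y_R$ is faithful and has a class. For $S\subset\Gamma$, there is an idempotent $e_S\in\mathcal B$ that equals $1$ exactly at the points whose class lies in $S$. The $\mathcal T$-module $e_S\mathcal B$ is free of rank
\[
\delta_S=\sum_{\gamma\in S}|Y\cap\Sigma_\gamma| .
\]
If $Y_R$ has a point of class $\gamma$, then $|Y\cap\Sigma_\gamma|\geq D/g$.
\end{lemma}

\begin{proof}
By Lemma \ref{size}, $H^{p-1}\leq p^{1/2}$ on $Y_R$, so Lemma \ref{class} applies. Let $\bu\neq\bu'$ be in $P_0$, and let $L$ be a common period. The function $u-u'$ is not zero on the irreducible curve $Y$. Hence the divided difference of $f^L(z)-z$ at $u,u'$ vanishes identically on $Y$. At a point where $u=u'$, this would give a multiple root of $f^L(z)-z$. So all points of $Y_R$ are faithful.

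By interpolation over $\F$, there is a polynomial $\theta$ over $W$ in the differences $u-u'$ that reduces to $1$ at the points of $Y_R$ with class in $S$, and to $-1$ at the others. Then $|\theta^2-1|<1$ at every point, so $\theta^2-1$ is topologically nilpotent in $\mathcal B$ (\cite[\S6.2.3]{BGR}). The binomial series defines the required idempotent
\[
e_S=\tfrac12\left(1+\theta\,\bigl(1+(\theta^2-1)\bigr)^{-1/2}\right).
\]

A direct summand of $\mathcal B$ is free, and its rank can be read off the fibre $h=0$. By Proposition \ref{inertia}, this fibre is reduced and equals $Y\cap\Sigma(P)$. This gives the formula for $\delta_S$. If $Y_R$ has a point of class $\gamma$, then $e_{\{\gamma\}}\neq0$. So $Y\cap\Sigma_\gamma$ is non-empty, and it contains an inertia orbit.
\end{proof}

\subsection{Expansions at the other places}

\begin{lemma}\label{radius}
For $a\in A$, put $r_v(a)=|\mathcal J(a)|_v^2B_v^{-m}$. For suitable constants $B_v$, we have $r_v(a)\leq1$, and the expansions at $a$ of the coordinates of $Y$ in powers of $h$ converge and are bounded by $B_v$ on $|h|_v<r_v(a)$.
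\end{lemma}

\begin{proof}
We use the standard quantitative form of the inverse function theorem. Let $\Psi$ be analytic and bounded by $1$ on the open unit polydisc of $\C_v^{s+q}$, with $\Psi(0)=0$ and Jacobian determinant $j\neq0$ at $0$. Then its local inverse maps the open polydisc of radius $\eta|j|_v^2$ into the unit polydisc. Here $\eta=1$ for finite $v$, and otherwise $\eta>0$ depends only on the dimension, which is less than $2p$.

Let $\Phi$ be the map whose components are the left sides of \eqref{cycles} and $F_1,\dots,F_s$. It involves at most $2m$ iterations of $f$. By Lemma \ref{bounded}, all the orbits involved are bounded by $B_v$ at $a$. While a perturbation of these orbits is less than $1$, each iteration multiplies it by at most a constant. So, after enlarging $B_v$, the map $\Phi$ is bounded by $B_v$ on the open polydisc of radius $B_v^{-m}$ about $a$. For almost all $v$ everything is integral, and we may keep $B_v=1$.

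Rescale this polydisc and the target, and apply the inverse function theorem. Rescaling changes the Jacobian by a factor $B_v^{O(m)}$. The branch of $Y$ at $a$ is $h\mapsto\Phi^{-1}(0,\dots,0,h)$, and Cauchy's estimate gives $|\mathcal J(a)|_v\leq B_v^{O(m)}$. Enlarging $B_v$ once more proves the lemma.
\end{proof}

Since $\prod_{a\in A}\mathcal J(a)$ is a non-zero rational number, the product formula gives
\begin{equation}\label{total}
\sum_v\sum_{a\in A}\log\frac1{r_v(a)}=m|A|\sum_v\log B_v\leq Cm|A| .
\end{equation}

\subsection{The determinant}

\begin{proposition}\label{det}
Let $S$ be the set of classes of the points of $A$. Then
\[
|A|\left(\frac1{\delta_S}-\frac1\delta\right)\log R\leq Cm .
\]
\end{proposition}

\begin{proof}
Let $T$ be a large integer and put $M=T|A|$. In this proof, implied constants may depend on everything except $T$. Choose a basis $\psi_1,\dots,\psi_\delta$ of $\Q[Y]$ over $\Q[h]$ represented by polynomials with integer coefficients.

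\emph{Choice of columns.} Let $\mathcal I\subset\Q[Y]$ be the ideal of functions vanishing to order at least $T$ at each point of $A$. It has codimension $M$. Order the monomials $h^j\psi_i$ lexicographically by $(j,i)$. The set of leading monomials of elements of $\mathcal I$ is stable under multiplication by $h$. So the remaining monomials, which form a basis of $\Q[Y]/\mathcal I$, are
\begin{equation}\label{columns}
h^j\psi_i\quad(1\le i\le\delta,\ 0\leq j<j_i),\qquad\text{with }\sum_ij_i=M .
\end{equation}

For each $i$ there is a non-zero $\varphi\in\mathcal I$ with leading monomial $h^{j_i}\psi_i$. Since $Y$ is irreducible, the norm of $\varphi$ to $\Q[h]$ is non-zero. Its degree is at most $\delta j_i+O(1)$, and it equals $\dim\Q[Y]/(\varphi)\geq M$. Thus $j_i\geq M/\delta-O(1)$ for all $i$, and therefore $j_i=M/\delta+O(1)$. The sum of the exponents $j$ in \eqref{columns} is
\begin{equation}\label{sumj}
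\frac{M^2}{2\delta}+O(T).
\end{equation}

Form the matrix with rows $(a,\tau)$, for $a\in A$ and $0\leq\tau<T$, and with columns \eqref{columns}. Its entries are the coefficients of $h^\tau$ in the expansions of $h^j\psi_i$ at $a$. Its determinant $\Delta$ is non-zero. The group $G_\Q$ permutes the rows, so $\Delta^2\in\Q$.

\emph{Places $v\neq p$.} By Lemma \ref{radius}, the entries of row $(a,\tau)$ are $O(r_v(a)^{-\tau})$. Hence
\begin{equation}\label{otherplaces}
\log|\Delta|_v\leq\frac{T^2}2\sum_{a\in A}\log\frac1{r_v(a)}+O(T\log T).
\end{equation}
Outside a finite set of places independent of $T$, we have $B_v=r_v(a)=1$. There all the entries are integral, and $\log|\Delta|_v\leq0$.

\emph{The place $p$.} Expansion at $a\in A$ extends to a $\mathcal T$-algebra homomorphism $\mathcal B\to\C_p[[h]]$, which sends $e_S$ to $1$. So we may replace $\psi_i$ by $e_S\psi_i$.

Let $\vartheta_1,\dots,\vartheta_{\delta_S}$ be a basis of $e_S\mathcal B$ over $\mathcal T$. Each $\vartheta_l$ is a $\mathcal T$-linear combination of the $\psi_i$, and $r_p(a)\leq1\leq R$. So the coefficient of $h^\tau$ in the expansion of $h^\mu\vartheta_l$ at $a$ is $O(r_p(a)^{-\tau})$, uniformly in $\mu$. On the other hand,
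\[
e_Sh^j\psi_i=\sum_{l,\mu}\beta^{j,i}_{\mu,l}\,h^\mu\vartheta_l,\qquad |\beta^{j,i}_{\mu,l}|=O(R^{\,j-\mu}).
\]
Only the terms with $\mu<T$ contribute to our matrix, so we have written it as a product of two finite matrices.

In the Cauchy--Binet formula, each term corresponds to $M$ distinct pairs $(\mu,l)$. As $l$ takes only $\delta_S$ values, the sum of the $\mu$ over these pairs is at least $M^2/(2\delta_S)-O(T)$. Using \eqref{sumj} and the ultrametric inequality, we obtain
\begin{equation}\label{placep}
\log|\Delta|_p\leq\frac{T^2}2\sum_{a\in A}\log\frac1{r_p(a)}-\frac{M^2}2\left(\frac1{\delta_S}-\frac1\delta\right)\log R+O(T).
\end{equation}

The sum of the $\log|\Delta|_v$ is zero. Add \eqref{otherplaces} and \eqref{placep}, divide by $T^2|A|/2$, and let $T\to\infty$. The proposition follows from \eqref{total}.
\end{proof}

\subsection{Merging two critical points}

\begin{theorem}\label{spread}
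Let $P$ be an admissible extended portrait. Every $G_\Q$-orbit $A\subset\Sigma(P)$ meets all but a proportion
\[
Cm\sum_{i=1}^s\frac1{N_i}
\]
of the sets $\Sigma_\gamma$, $\gamma\in\Gamma$.
\end{theorem}

\begin{proof}
Let $S\subset S'$ be the sets of classes of the points of $A$ and of $Y_R$. Proposition \ref{inertia} and Lemma \ref{split} give
\[
|A|\geq\frac{|S|D}{g},\qquad\delta_S\leq|S|D,\qquad\delta-\delta_S\geq\frac{|S'\setminus S|D}{g},\qquad\delta\leq|\Gamma|D .
\]
By Proposition \ref{det},
\begin{equation}\label{step}
\frac{|S'\setminus S|}{|\Gamma|}\leq g^2\,\frac{|A|}{\delta_S}\,\frac{\delta-\delta_S}{\delta}\leq\frac{Cm}{N_s}.
\end{equation}
We now argue by induction on $s$, for all multiplicities at once, with the constant of \eqref{step}.

Let $s=1$. Then $f=z^p+b$, and $X$ is finite and flat over the $b$-line. By Theorem \ref{bousch}, the Galois group of $\C(b)$ is transitive on the equivariant injections of $P_0$ into the periodic points of $f$. So only one component of $X_\Q$ contains faithful points, and it is $Y$. Thus $\Sigma(P)\subset Y$ and $S'=\Gamma$.

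Let $s\geq2$. The function $c_s-c_1$ has a zero $a'\in Y(\overline\Q)$. The Galois orbit $A'$ of $a'$ lies in $Y$. By Lemma \ref{size} we have $H=1$ on $A'$, so $A'\subset Y_R$. By Lemma \ref{split}, the points of $A'$ are faithful.

The locus $c_s=c_1$ is the family \eqref{normal} with $s-1$ critical points, of multiplicities $\nu_1+\nu_s,\nu_2,\dots,\nu_{s-1}$. For this family $P_{s-1}$ is an admissible extended portrait. Its equations are $F_1,\dots,F_{s-1}$, and its set of classes is again $\Gamma$. By Proposition \ref{inertia}, $A'\subset\Sigma(P_{s-1})$. The classes of $A'$ belong to $S'$, so the induction hypothesis gives
\[
\frac{|\Gamma\setminus S'|}{|\Gamma|}\leq Cm\sum_{i<s}\frac1{N_i}.
\]
Adding \eqref{step} completes the proof.
\end{proof}

\begin{corollary}\label{orbits}
There is a constant $C_1$ with the following property. Let $P$ be admissible, with $p^{\ell_i}\geq C_1m$ for all $i$. Then every $G_\Q$-orbit in $\Sigma(P)$ misses at most a proportion $p^{-p}$ of the classes. There are at most $(p-1)^{s-1}$ orbits, and each has at least $C^{-1}p^m$ elements.
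\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{spread}. So each Galois orbit contains at least $(1-p^{-p})|\Gamma|$ of the $g|\Gamma|$ inertia orbits. As $g+1<p^p$, there are at most $g$ Galois orbits. An inertia orbit has $(p-1)p^{m-|P_0|-s}$ elements, and $|\Gamma|$ is comparable to $p^{|P_0|}$. This gives the lower bound.
\end{proof}

\section{The bicritical case}\label{bi}

Let $s=2$ and let $P$ be an admissible portrait, so that it has one or two cycles. When $\hat\bx_i$ and $\hat\bc_j$ lie on a common cycle, of length $n$, let $e_{ij}\in[1,n/2]$ be their distance along it, measured the shorter way round. We consider two further conditions:
\begin{itemize}
\item[(B1)] $p^{n/2-e_{ij}}\geq C_2m$ whenever $e_{ij}$ is defined;
\item[(B2)] if there is only one cycle, the four numbers $e_{ij}$ are distinct.
\end{itemize}

Let $L$ be the least common multiple of the periods, and let $\mathrm N_n$ be the norm from $\F_{p^n}$ to $\F_p$. The element $\kappa_2(\gamma)$ of \eqref{kappa} lies in $\F_{p^L}^\times$. Call a class $\gamma$ \emph{good} if $\mathrm N_L(\kappa_2(\gamma))$ generates $\F_p^\times$.

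\begin{lemma}\label{frobenius}
If $\gamma$ is good, then $\Sigma_\gamma$ lies in one $G_\Q$-orbit.
\end{lemma}

\begin{proof}
Choose an element of the decomposition group at $p$ that acts on $\F$ by $w\mapsto w^{p^L}$. It fixes the point \eqref{residue}, so it preserves $\Sigma_\gamma$. It sends the inertia orbit with invariant $\xi_2$ to the one with invariant
\[
\xi_2^{p^L}=\kappa_2(\gamma)^{(p^L-1)/(p-1)}\,\xi_2=\mathrm N_L(\kappa_2(\gamma))\,\xi_2 .
\]
So it permutes the $p-1$ inertia orbits transitively.
\end{proof}

\begin{lemma}\label{good}
Suppose $\gcd(\nu_1,\nu_2)=1$. If $C_2$ is large enough and {\rm(B1)}, {\rm(B2)} hold, then at least a proportion $1/p$ of the classes are good.
\end{lemma}

\begin{proof}
Both $\nu_j$ are prime to $\nu_1+\nu_2=p-1$. Let $\chi$ be a non-trivial character of $\F_p^\times$. We show that the mean of $\chi(\mathrm N_L(\kappa_2(\gamma)))$ is $O(1/C_2)$. Each class comes from exactly $p$ injections, so we may average over injections.

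Suppose there is one cycle, of length $n=L$. An injection is determined by an element $w\in\F_{p^n}$ of degree $n$, and all but $O(p^{n/2})$ elements have this degree. The norm is invariant under Frobenius. Hence
\begin{equation}\label{twist}
\mathrm N_n\bigl(\gamma(\hat\bx_i)-\gamma(\hat\bc_j)\bigr)=\pm\mathrm N_n\bigl(w^{p^{e_{ij}}}-w\bigr),
\end{equation}
with a sign independent of $w$. Up to a constant of modulus one, we are therefore averaging $\chi\circ\mathrm N_n$ over the values of
\[
G(w)=\prod_{j=1}^2\left(\frac{w^{p^{e_{2j}}}-w}{w^{p^{e_{1j}}}-w}\right)^{\nu_j}.
\]
Let $e=\max e_{ij}$. By (B2), an element of degree $e$ over $\F_p$ is a zero or pole of $G$ of order $\nu_1$ or $\nu_2$. There are at most $4p^e$ zeros and poles. By Theorem \ref{weil} and (B1), the mean is $O(p^{e-n/2})=O(1/C_2)$.

Suppose there are two cycles, with $\hat\bc_i$ on the cycle of length $n_i$. The integers $L/n_1$ and $L/n_2$ are coprime, so $\chi^{L/n_i}$ is non-trivial for some $i$. Exchanging the indices only inverts $\kappa_2$, so we may assume $i=1$. Fix $\gamma$ on the second cycle, and let $Z\subset\F$ be its image. Since $n_2\geq2$ by (A2), we have $0\notin Z$. The element $w=\gamma(\hat\bc_1)$ ranges over all but $O(p^{n_1/2}+m)$ elements of $\F_{p^{n_1}}$.

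We examine the four factors of $\kappa_2(\gamma)$.
\begin{itemize}
\item The factor $\gamma(\hat\bx_2)-\gamma(\hat\bc_2)$ is constant.
\item As in \eqref{twist}, $\gamma(\hat\bx_1)-\gamma(\hat\bc_1)$ has norm $\pm\mathrm N_{n_1}(w^{p^{e_{11}}}-w)^{L/n_1}$.
\item Each of the other two has norm $\pm\mathrm N_L(w-\zeta)$ for a fixed $\zeta\in Z$. This equals $\pm\mathrm N_{n_1}(Q_\zeta(w))$, where $Q_\zeta$ is the characteristic polynomial of $\zeta\in\F_{p^L}$ over $\F_{p^{n_1}}$. All its roots lie in $Z$.
\end{itemize}
So we are averaging $\chi\circ\mathrm N_{n_1}$ over the values of a rational function with at most $p^{e_{11}}+m$ zeros and poles. Its pole at $0$ has order $\nu_1L/n_1$, which is not divisible by the order of $\chi$. By Theorem \ref{weil} and (B1), the mean is $O(mp^{e_{11}-n_1/2})=O(1/C_2)$.

In both cases, $\mathrm N_L(\kappa_2(\gamma))$ equals a given generator of $\F_p^\times$ for a proportion $1/(p-1)+O(1/C_2)$ of the classes.
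\end{proof}

\begin{theorem}\label{bicritical}
Let $s=2$ and $\gcd(\nu_1,\nu_2)=1$. Let $P$ be an admissible portrait with $p^{\ell_1},p^{\ell_2}\geq C_1m$ that satisfies {\rm(B1)} and {\rm(B2)}. Then $\Sigma(P)$ is exactly one $G_\Q$-orbit.
\end{theorem}

\begin{proof}
The set $\Sigma(P)$ is non-empty by Proposition \ref{inertia}. Since $2p^{-p}<1/p$, Corollary \ref{orbits} and Lemma \ref{good} show that any two orbits meet a common good class. By Lemma \ref{frobenius}, they coincide.
\end{proof}

\section{Counting portraits}\label{count}

\begin{lemma}\label{generic}
Let $s\geq2$. Almost every portrait satisfies the hypotheses of Corollary \ref{orbits}. If $s=2$, almost every portrait also satisfies {\rm(B1)} and {\rm(B2)}.
\end{lemma}

\begin{proof}
We first describe the portraits of size $m$ with $q$ cycles. There are boundedly many choices for the numbering of the critical points, and for the cycle or earlier branch on which each $\phi^{\ell_r+1}(\bc_r)$ lies. After these choices, the portrait is determined by $2s$ integers of size $O(m)$:
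\begin{itemize}
\item the $q$ periods and the $s$ numbers $\ell_r$;
\item the position $j_r$ of $\phi^{\ell_r+1}(\bc_r)$ on its cycle or branch, for each of the $s-q$ indices $r$ such that an earlier critical orbit reaches the same cycle.
\end{itemize}
Positions on a cycle are measured from the point where the first orbit enters it. These integers satisfy
\begin{equation}\label{sizeeq}
\sum_jn_j+\sum_r(\ell_r+1)=m,
\end{equation}
which we may use to eliminate any one period or any one $\ell_r$. The portraits with $q=s$ already number at least a constant times $m^{2s-1}$. So it suffices to show that each condition fails for $O(m^{2s-2+\varepsilon})$ portraits.

The conditions $p^{\ell_r}<C_1m$ and $\ell_i=\ell_r$ hold for $O(m^{2s-2}\log m)$ choices. Next consider a congruence modulo a period $n$, in which another free parameter appears with coefficient $\pm1$ or $\pm2$. Its number of solutions is
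\[
O\Bigl(\sum_{n\leq m}m^{2s-2}/n\Bigr)=O(m^{2s-2}\log m).
\]
Every failure of (A2) is of this kind. The equality $\hat\bx_r=\hat\bc_r$ means $\ell_r\equiv0$, and we can eliminate a different $\ell_i$. For $i<r$, increasing $j_r$ by one moves $\hat\bx_r,\hat\bc_r$ one step and fixes $\hat\bx_i,\hat\bc_i$. So a coincidence between these shadows is a congruence in $j_r$.

Now let $s=2$. A failure of (B1) implies one of $O(\log m)$ congruences of the same kind. For (B2), let $\alpha$ be the displacement from $\hat\bx_1$ to $\hat\bx_2$, which involves $j_2$ with coefficient $1$. The four displacements from $\hat\bc_j$ to $\hat\bx_i$ are
\[
\ell_1,\qquad\ell_2,\qquad\ell_1+\alpha,\qquad\ell_2-\alpha\pmod n .
\]
After eliminating $\ell_2$, an equality up to sign between two of these is again a congruence of the same kind, unless it reads $\ell_1+\ell_2\equiv0$. By \eqref{sizeeq}, this last congruence says that $n$ divides $m-2$. It holds for $O(m^{2+\varepsilon})$ portraits.
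\end{proof}

\begin{proof}[Proofs of Theorems \ref{theorem1} and \ref{theorem2} and of Corollary \ref{coro}]
Theorem \ref{theorem1} follows from Theorem \ref{bicritical} and Lemma \ref{generic}. Theorem \ref{theorem2} follows from Proposition \ref{inertia}, Corollary \ref{orbits} and Lemma \ref{generic}.

For an arbitrary portrait, take $b$ and the images of the $m$ elements of $P$ as unknowns. They satisfy one linear equation and $m$ equations of degree at most $p$. By Lemma \ref{bounded} the solution set is bounded, hence finite. So $|\Sigma(P)|\leq p^m$ by B\'ezout's theorem. Almost every portrait has $|\Sigma(P)|\geq C^{-1}p^m$. The exceptional portraits therefore account for a proportion $O(m^{-1+\varepsilon})$ of the polynomials, which proves Corollary \ref{coro}.
\end{proof}

\section{A study of the remaining cases}\label{remaining}

\begin{remark}
For $s\geq3$, the inertia orbits in a class form a torsor under $(\F_p^\times)^{s-1}$, on which Frobenius acts by a translation. This group is not cyclic, so the argument of Section \ref{bi} cannot give transitivity. We do not know whether the bound $(p-1)^{s-1}$ in Theorem \ref{theorem2} can be replaced by $1$.
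\end{remark}

\begin{remark}
Admissibility excludes periodic critical points, and also critical points that land on a fixed point. For these the corresponding local equation is not wildly ramified, and Theorem \ref{eisenstein} does not apply. Some restriction like (A1) is to be expected. If a cubic portrait has an automorphism exchanging $\bc_1$ and $\bc_2$, then the odd polynomials in $\Sigma(P)$ form a Galois stable subset.
\end{remark}

\end{document}
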